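\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\CH{{\mathcal H}}
\def\CZ{{\mathcal Z}}

\begin{document}

\title[Lattice tiling and limit cycles]
{Lattice tiling and limit cycles of planar polynomial vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lower bounds in Hilbert's sixteenth problem are derived from sums over
lattices. The main result is that a planar polynomial
vector field of degree $n$ can have $n^{5/2-o(1)}$ limit cycles. Hence the
order $n^2\log n$, reached by Christopher and Lloyd in 1995, is not the true
order of the Hilbert number. For the infinitesimal problem, Abelian integrals
with $c\,n^2(\log n)^2$ isolated zeros are constructed.
\end{abstract}

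\maketitle

\section{Introduction}

For real polynomials $P$ and $Q$ in two variables, a {\it limit cycle} of the
system
\begin{equation}\label{system}
   \dot x=P(x,y),\qquad \dot y=Q(x,y)
\end{equation}
is a periodic orbit that is isolated among the periodic orbits. The
{\it Hilbert number} $\CH(n)$ is the supremum of the number of limit cycles
over all such systems with $\deg P,\deg Q\le n$. To estimate it is the second
part of Hilbert's sixteenth problem; see \cite{Il} for the history. Smale
\cite{Sm} asked whether $\CH(n)$ is bounded by a power of $n$, and Lloyd
\cite{Ll} suggested that $\CH(n)=O(n^3)$.

Our interest is in lower bounds. The system has about $n^2$ coefficients, and
bounds of order $n^2$, in which each cycle uses up a coefficient, go back to
Otrokov and Ilyashenko (see \cite{Il,Li}). Christopher and Lloyd \cite{CL}
gained a logarithm by folding the plane repeatedly. Their construction was
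refined by Li, Chan and Chung (see \cite{Li}) and by Han and Li \cite{HL},
who proved that
\begin{equation}\label{known}
   \CH(n)\ge \Big(\frac1{2\log 2}-o(1)\Big)\,n^2\log n .
\end{equation}
Canard cycles lead to the same order \cite{ACDP}. We know of no lower bound
of a larger order. The same is true for the infinitesimal problem, which asks
for the largest number $\CZ(n)$ of isolated ovals $\gamma$ among the level
curves of a polynomial $F$ such that $\oint_\gamma\omega=0$. Here
$\deg F\le n+1$ and $\omega$ is a polynomial $1$-form of degree at most $n$.
An explicit upper bound for $\CZ(n)$ is given in \cite{BNY}.

In this paper we settle the question whether $n^2\log n$ is the true order of
$\CH(n)$. It is too small by a power of $n$. We prove in Theorem
\ref{thm:main} that, with an absolute constant $C$ and for all large $n$,
\begin{equation}\label{main}
   \CH(n)\ge n^{5/2}\exp\big(-C\sqrt{\log n\,\log\log n}\,\big).
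\end{equation}
In particular, no exponent below $5/2$ is possible in Smale's problem. We also
prove, in Theorem \ref{thm:abel}, that $\CZ(n)\ge c\,n^2(\log n)^2$.

Section 3 draws on the construction of cubature formulas by Li, Sun and
Xu \cite{LSX1,LSX2}. There a lattice tiling gives a sum with equal weights
that annihilates all exponentials except those aliased to a constant, and the
cosine substitution carries this over to algebraic polynomials. For cubature
one keeps the aliased frequencies out of the space. We use them instead, and
for many lattices at once. In Section 4, the first variation of the return map around a
center will be a sum over a coset of a lattice. It removes all parts of the
perturbation but one, and the part that survives produces about $n$ limit
cycles. All the cosets that we use for one lattice share this part, so that
the same coefficients serve at many centers.

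Several other ideas are borrowed. Section 3 can be read as a two parameter
form of the folding in \cite{CL}. Recovering one symbol from many disjoint
groups of coordinates is the principle of locally decodable codes
\cite{KT,Ye}; Propositions \ref{prop:exp} and \ref{prop:poly} are real
versions of matching vector codes and of Reed--Muller codes. The generic
projection of a grid in Lemma \ref{lem:lines} is a standard device of
incidence geometry, and the function $B$ in Section 4.3 is the logarithmic
barrier of linear programming.

Our results do not decide the questions of Smale and Lloyd. Theorem
\ref{thm:transfer} reduces further progress to a problem of linear algebra on
finite subsets of a lattice, but it cannot give more than $O(n^3)$ cycles. It
would be interesting to know whether it can give $n^{3-o(1)}$.

Section 2 collects the facts that we need on lattice sums and on the
perturbation of ovals. Abelian integrals are treated in Section 3. The bound
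\eqref{main} is proved in Section 4, which does not depend on Section 3.

\section{Lattice sums and perturbation of ovals}

We need the discrete orthogonality relation of \cite[Section 2]{LSX2} only
for lattices of rank one. For integers $q\ge1$ and $k$ it reads
\begin{equation}\label{ortho}
   \frac1q\sum_{j=0}^{q-1}e^{2\pi i jk/q}=
   \begin{cases}1,& k\equiv0 \bmod q,\\ 0,&\hbox{otherwise}.\end{cases}
\end{equation}
A set tiles with a lattice if the translates of its characteristic function
add up to one. Following \cite{KL}, we allow other functions and other sums.
A function $u$ on $\ZZ^e$ {\it tiles with the lattice $\ZZ v$ at level $c$} if
$$
   \sum_{j\in\ZZ}u(t+jv)=c\qquad\hbox{for all } t\in\ZZ^e,
$$
each sum having finitely many nonzero terms.

Limit cycles will come from the classical criterion of Poincar\'e and
Pontryagin, whose proof we recall. An {\it oval} of $F$ is a closed component
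of a level curve on which $dF\ne0$, oriented counterclockwise. The equation
$P\,dy-Q\,dx=0$ stands for the system \eqref{system}.

\begin{lem}\label{lem:PP}
Let the function $F$ and the $1$-form $\omega$ be real analytic on an open
annulus filled by ovals $\gamma_h\subset\{F=h\}$. If
$I(h)=\oint_{\gamma_h}\omega$ takes nonzero values of alternating signs at
$h_1<\dots<h_M$, then $dF+\varepsilon\omega=0$ has at least $M-1$ limit
cycles in the annulus for all small $\varepsilon>0$.
\end{lem}

\begin{proof}
Take a gradient line of $F$ as a transversal, with parameter $h=F$. For small
$\varepsilon$, the counterclockwise return map $R_\varepsilon$ is defined and
analytic near $[h_1,h_M]$. Since $dF=-\varepsilon\omega$ along an orbit,
$$
   R_\varepsilon(h)-h=-\varepsilon I(h)+O(\varepsilon^2).
$$
The left side therefore changes sign in each interval $(h_j,h_{j+1})$. By
analyticity its zeros are isolated, and they correspond to distinct limit
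cycles.
\end{proof}

\section{Abelian integrals and limit cycles on the square}

In this section we perturb the Hamiltonian
\begin{equation}\label{cheb}
   F(x,y)=T_{N_1}(x)+T_{N_2}(y),\qquad N_1=2^{\mu+1},\quad N_2=3^{\nu},
\end{equation}
where $\mu,\nu\ge1$. As usual, $T_k(\cos\theta)=\cos k\theta$ and
$U_{k-1}(\cos\theta)=\sin k\theta/\sin\theta$. We first sort some of the
centers into lattices, then compute the integrals, and finally count their
zeros.

\subsection{Lattice nodes and aliasing}
Let $(p,q)$ be either $(2,4)$ or $(3,3)$. For $a\ge0$ define
$$
   \Theta_a^{(p)}:=\Big\{\frac{2\pi j}{q\,p^a}:\ j\equiv\pm1\bmod q\Big\}
   \cap(0,\pi).
$$
This set comes from a coset of the lattice $2\pi p^{-a}\ZZ$ on the circle by
identifying $\theta$ with $-\theta$, and it has $p^a$ points. If
$\theta\in\Theta_a^{(p)}$ and $k=p^ak'$, then
\begin{equation}\label{alias}
   \sin k\theta=\pm\sin\frac{2\pi k'}{q},
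\end{equation}
with a sign that depends on $\theta$ only. The right side vanishes if and
only if $p$ divides $k'$.

For $0\le a<\mu$ and $0\le b<\nu$, put
$X_{a,b}:=\Theta_a^{(2)}\times\Theta_b^{(3)}$. These sets are disjoint. Let
$\Lambda_{a,b}$ be the set of integer pairs $(k,l)$ with $0<k<N_1$ and
$0<l<N_2$ such that $2^a$ is the exact power of $2$ in $k$ and $3^b$ is the
exact power of $3$ in $l$. Then
\begin{equation}\label{count}
   |X_{a,b}|=2^a3^b,\qquad
   |\Lambda_{a,b}|=\frac{N_1N_2}{3\cdot 2^a3^b}\ge4 .
\end{equation}

\subsection{A formula for the integrals}
The substitution $x=\cos\theta$, $y=\cos\phi$ is an orientation preserving
diffeomorphism of $(0,\pi)^2$ onto $(-1,1)^2$. If
$(\theta_0,\phi_0)\in X_{a,b}$, then $N_1\theta_0$ and $N_2\phi_0$ are
multiples of $2\pi$. The rectangles $|\theta-\theta_0|<\pi/N_1$,
$|\phi-\phi_0|<\pi/N_2$ are therefore disjoint and lie in $(0,\pi)^2$. On such
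a rectangle we use the coordinates
$$
   X=\sin\tfrac{N_1(\theta-\theta_0)}2,\qquad
   Y=\sin\tfrac{N_2(\phi-\phi_0)}2 ,
$$
in which $F=2-2(X^2+Y^2)$. Thus every node is surrounded by the ovals
$\gamma_\tau=\{X^2+Y^2=\tau\}$, $0<\tau<1$.

For $\alpha,\beta>0$ and $z,\tau<1$ define
$$
   c_\alpha(z):=\frac{\cos(2\alpha\arcsin\sqrt z)}{\sqrt{1-z}},\qquad
   J_{\alpha,\beta}(\tau):=\iint_{X^2+Y^2\le1}
      c_\alpha(\tau X^2)\,c_\beta(\tau Y^2)\,dX\,dY .
$$
The numerator of $c_\alpha$ is even in $\sqrt z$, so both functions are real
analytic on $(-\infty,1)$.

\begin{lem}\label{lem:J}
For $0<k<N_1$ and $0<l<N_2$, let
$\omega_{k,l}:=k^{-1}T_k(x)U_{l-1}(y)\,dy$. Around the node
$(\theta_0,\phi_0)$,
\begin{equation}\label{integral}
   \oint_{\gamma_\tau}\omega_{k,l}
   =\frac{4\tau}{N_1N_2}\,\sin k\theta_0\,\sin l\phi_0\;
     J_{k/N_1,\,l/N_2}(\tau).
\end{equation}
Moreover, the functions $J_{k/N_1,\,l/N_2}$ are linearly independent on
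$(0,1)$.
\end{lem}

\begin{proof}
We have $d\omega_{k,l}=\sin k\theta\sin l\phi\,d\theta\wedge d\phi$. The
interior of $\gamma_\tau$ is symmetric in $\theta-\theta_0$ and in
$\phi-\phi_0$. Hence, by Green's formula, the integral equals
$$
   \sin k\theta_0\sin l\phi_0\iint
   \cos k(\theta-\theta_0)\cos l(\phi-\phi_0)\,d\theta\,d\phi ,
$$
taken over that interior. Changing variables to $X,Y$ and rescaling by
$\sqrt\tau$ gives \eqref{integral}.

For $z\ge0$,
$$
   c_\alpha(-z)=\frac{\cosh(2\alpha\operatorname{arsinh}\sqrt z)}{\sqrt{1+z}}
   \asymp(1+z)^{\alpha-1/2}.
$$
For fixed $c>0$ we have
$\int_{-c}^c(1+\lambda X^2)^{\alpha-1/2}dX\asymp\lambda^{\alpha-1/2}$ as
$\lambda\to\infty$. Since the disk lies between two squares, it follows that
$J_{\alpha,\beta}(-\lambda)\asymp\lambda^{\alpha+\beta-1}$. The numbers
$k/N_1+l/N_2$ are distinct, because $N_1$ and $N_2$ are coprime. The
functions are thus independent on $(-\infty,0)$ and, being analytic, on
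$(0,1)$.
\end{proof}

\subsection{Zeros of the integrals}

\begin{thm}\label{thm:abel}
There is a polynomial $1$-form $\omega$ of degree less than $N_1+N_2$ whose
integral over the ovals of \eqref{cheb} has at least $\mu\nu N_1N_2/4$ sign
changes. Consequently, $\CZ(n)\ge c\,n^2(\log n)^2$ for some $c>0$ and all
large $n$.
\end{thm}

\begin{proof}
Fix $(a,b)$ and let $M=|\Lambda_{a,b}|$. Any $M$ independent functions admit
$M$ points at which interpolation by their span is solvable. By Lemma
\ref{lem:J} and \eqref{alias}, there is therefore a linear combination
$\omega^{a,b}$ of the forms $\omega_{k,l}$, $(k,l)\in\Lambda_{a,b}$, whose
integral around one node of $X_{a,b}$ alternates in sign at $M$ values of
$\tau$. By \eqref{alias}, its integral around any other node of $X_{a,b}$ is
the same function of $\tau$ up to sign.

Now let $\omega=\sum_{a,b}R^{a+b}\omega^{a,b}$. Around a node of $X_{a,b}$,
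the integral of $\omega^{a',b'}$ vanishes if $a'>a$ or $b'>b$, again by
\eqref{alias}. All remaining terms other than $\omega^{a,b}$ have
$a'+b'<a+b$. Hence all the alternations persist when $R$ is large. By
\eqref{count}, each of the $\mu\nu$ pairs $(a,b)$ contributes at least
$|X_{a,b}|(M-1)\ge N_1N_2/4$ sign changes. The corresponding zeros are
isolated by analyticity. For the last statement, take for $N_1$ and $N_2$ the
largest powers of $2$ and $3$ not exceeding $n/2$.
\end{proof}

By Lemma \ref{lem:PP}, the same lower bound holds for $\CH(n)$, which already
improves \eqref{known}. Each lattice $X_{a,b}$ accounts for about $n^2$
cycles, and there are about $(\log n)^2$ lattices. In the next section the
number of lattices will be a power of $n$.

\section{Limit cycles from lattices of higher dimension}

We now work with many lattices of rank one in $\ZZ^e$. Points of $\ZZ^e$ will
become lines in the plane, and cosets of the lattices will become pencils of
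lines. A nest of limit cycles is then placed at the vertex of each pencil.

\subsection{Separating systems and lattice tiling}
Let $\Xi\subset\ZZ^e$ be finite and let $v$ be a primitive integer vector. A
{\it row of direction $v$} is a set $\Xi\cap(t+\ZZ v)$ with at least two
points. A {\it separating system of type $(m,r,k)$}, where $r,k\ge1$,
consists of
\begin{itemize}
\item a set $\Xi\subset\ZZ^e$ of $m$ points,
\item a set $V\subset\ZZ^e$ of $r$ pairwise nonparallel primitive vectors,
\item for each $v\in V$, a family $\mathcal G_v$ of $k$ rows of direction $v$
and a function $u_v:\Xi\to\RR$,
\end{itemize}
such that, for all $v,v'\in V$ and $G\in\mathcal G_v$,
\begin{equation}\label{sep}
   \sum_{t\in G}u_{v'}(t)\ne0\quad\Longleftrightarrow\quad v'=v .
\end{equation}
The functions $u_v$ are then linearly independent, so that $r\le m$. We look
for systems in which the total number $rk$ of rows is much larger than $m$.

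Write $[N]:=\{0,1,\dots,N-1\}$, and let $d\ge1$ and $w\ge2$ be integers. Our
first system comes directly from discrete Fourier analysis.

\begin{prop}\label{prop:exp}
Let $q=2dw^2+1$. There is a separating system with
$$
   r=w^d,\qquad k=q^2(qw)^d,\qquad m=2^{d+1}qk .
$$
\end{prop}

\begin{proof}
Let $\Xi=[q]\times[2qw]^d\times[2q^2]$. For $z\in[w]^d$ put
$$
   v_z=(1,z,|z|^2),\qquad \xi_z=(|z|^2,-2z,1),\qquad
   u_{v_z}(t)=\cos\frac{2\pi\,\xi_z\cdot t}{q}.
$$
Take the rows $\{t+jv_z:j\in[q]\}$ with $t\in\{0\}\times[qw]^d\times[q^2]$.
We have $\xi_{z'}\cdot v_z=|z-z'|^2<q$. By \eqref{ortho}, the sum of
$u_{v_{z'}}$ over such a row is zero if $z'\ne z$. If $z'=z$, it is
$q\cos(2\pi\xi_z\cdot t/q)$, which is not zero since $q$ is odd.
\end{proof}

For fixed $d$ this gives $rk\asymp m^{1+(d-2)/(3d+6)}$. The rows can be
shortened if the exponentials are replaced by polynomials. We then obtain
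functions that tile with all the lattices at once, at level one with one of
them and at level zero with the others.

\begin{prop}\label{prop:poly}
Let $s=d(w-1)$. There is a separating system with
$$
   r=w^d,\qquad k=(sw)^d,\qquad m=2^d(s+1)k .
$$
\end{prop}

\begin{proof}
Write $t=(t_0,\dots,t_d)\in\ZZ^{d+1}$ and let $V=\{1\}\times[w]^d$. For
$v\in V$ define
$$
   P_v(t):=\prod_{i=1}^d\ \prod_{c\in[w],\,c\ne v_i}\frac{t_i-c\,t_0}{v_i-c}.
$$
This polynomial is homogeneous of degree $s$, and $P_{v'}(v)=\delta_{v,v'}$
for $v,v'\in V$. Put
$$
   u_v(t):=\frac{(-1)^{s-t_0}}{t_0!\,(s-t_0)!}\,P_v(t)
   \quad\hbox{if } 0\le t_0\le s,
$$
and $u_v(t):=0$ otherwise. Every coset of $\ZZ v$ contains a point $t$ with
$t_0=0$. The polynomial $j\mapsto P_{v'}(t+jv)$ has degree at most $s$, and
its coefficient of $j^s$ is $P_{v'}(v)$. This coefficient is also its divided
difference at $0,1,\dots,s$. Therefore
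\begin{equation}\label{tiling}
   \sum_{j\in\ZZ}u_{v'}(t+jv)
   =\sum_{j=0}^s\frac{(-1)^{s-j}}{j!\,(s-j)!}\,P_{v'}(t+jv)=\delta_{v,v'} ;
\end{equation}
that is, $u_{v'}$ tiles with $\ZZ v$ at level $\delta_{v,v'}$.

Now let $\Xi=[s+1]\times[2sw]^d$. If $t\in\{0\}\times[sw]^d$, then the row of
direction $v$ through $t$ consists of all the points $t+jv$, $0\le j\le s$.
For these $k$ rows, \eqref{sep} follows from \eqref{tiling}.
\end{proof}

\subsection{From lattices to pencils of lines}

\begin{lem}\label{lem:lines}
For every separating system there are distinct affine functions
$\ell_t:\RR\to\RR$, $t\in\Xi$, and distinct real numbers $x_v$, $v\in V$, such
that
\begin{equation}\label{pencil}
   \ell_t(x_v)=\ell_{t'}(x_v)\quad\Longleftrightarrow\quad t-t'\in\ZZ v .
\end{equation}
\end{lem}

\begin{proof}
Let $S$ be the finite set of nonzero vectors in $(\Xi-\Xi)\cup V$. For
$a,b\in\RR^e$ put
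$$
   \Delta(z,v):=(b\cdot z)(a\cdot v)-(a\cdot z)(b\cdot v).
$$
If $z$ and $v$ are not parallel, this is a nonzero polynomial in $(a,b)$. We
can therefore choose $a$ and $b$ so that $a\cdot z\ne0$ for all $z\in S$, and
$\Delta(z,v)\ne0$ for all nonparallel $z\in S$ and $v\in V$. Define
$$
   \ell_t(x):=(a\cdot t)\,x+b\cdot t,\qquad x_v:=-\frac{b\cdot v}{a\cdot v}.
$$
The slopes are distinct, and so are the $x_v$. Finally,
$\ell_t(x_v)-\ell_{t'}(x_v)=\Delta(t-t',v)/(a\cdot v)$ vanishes exactly when
$t-t'\in\RR v$. As $v$ is primitive, this means $t-t'\in\ZZ v$.
\end{proof}

We write $L_t(x,y):=y-\ell_t(x)$. By \eqref{pencil}, each row
$G\in\mathcal G_v$ determines a point $p_G$, with abscissa $x_v$, such that
\begin{equation}\label{vertex}
   L_t(p_G)=0\quad\Longleftrightarrow\quad t\in G .
\end{equation}
These $rk$ points are distinct.

\subsection{The vector field}

\begin{thm}\label{thm:transfer}
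If there is a separating system of type $(m,r,k)$, then
$$
   \CH(6m)\ge rk\,(m-1).
$$
\end{thm}

\begin{proof}
We use the equation $dF+\varepsilon\omega=0$, where $F=A+\kappa B$,
$$
   A(x):=\prod_{v\in V}(x-x_v)^2,\qquad
   B(x,y):=-\sum_{t\in\Xi}\log|\rho^2-L_t^2|,
$$
and
\begin{equation}\label{omega}
   \omega:=\sum_{t\in\Xi}g_t(x)\,\frac{\eta\,dL_t}{L_t^2+\eta^2},\qquad
   g_t(x):=\sum_{v\in V}u_v(t)f_v(x).
\end{equation}
The number $\rho>0$, the polynomials $f_v$, and the numbers
$\kappa,\eta,\varepsilon>0$ are chosen in this order. Throughout, $v$ runs
over $V$ and $G$ over $\mathcal G_v$, so that each choice is subject to
finitely many conditions.

\smallskip
{\it Step 1: the ovals.} Define
$$
   C_G:=\{(x,y):\ |L_t(x,y)|<\rho\ \hbox{ for all } t\in G\}.
$$
At least two distinct lines $L_t=0$, $t\in G$, pass through $p_G$. Hence
$C_G$ is a bounded open convex polygon that contains $p_G$ and has diameter
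$O(\rho)$. By \eqref{vertex}, and since $A''(x_v)>0$, we can fix $\rho$ so
small that the polygons $C_G$ are disjoint and, on the closure of each $C_G$,
$$
   A''(x)>0,\qquad |L_t|>\rho\quad\hbox{for } t\notin G .
$$
Each function $-\log|\rho\pm L_t|$, $t\in\Xi$, is analytic, convex and
bounded below on $C_G$. The terms with $t\in G$ make the Hessian of $B$
positive definite, and they make $B$ tend to $+\infty$ at the boundary of
$C_G$. For every $\kappa>0$, the function $F$ has these two properties as
well. Its only critical point in $C_G$ is thus its minimum, and the rest of
$C_G$ is an annulus filled by the convex ovals
$$
   \gamma_{G,h}:=\{F=h\}\cap C_G .
$$

\smallskip
{\it Step 2: the polynomials.} Choose $\delta>0$ such that
$(x,\ell_t(x))\in C_G$ whenever $t\in G$ and $|x-x_v|\le\delta$. On
$[x_v-\delta,x_v+\delta]$, the function $A$ is strictly convex and has its
minimum $0$ at $x_v$. Fix
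$$
   0<h_1<\dots<h_m<\min_{v,\,\pm}A(x_v\pm\delta),
$$
and let $x^-_{v,j}<x_v<x^+_{v,j}$ be the two solutions of $A(x)=h_j$ in that
interval. For each $v$ these are $2m$ distinct points. Let $f_v$ be the
polynomial of degree at most $2m-1$ with
\begin{equation}\label{interp}
   f_v(x^+_{v,j})=(-1)^j,\qquad f_v(x^-_{v,j})=0,\qquad 1\le j\le m .
\end{equation}
Neither $f_v$ nor $g_t$ depends on $\kappa$ or $\eta$.

\smallskip
{\it Step 3: the integrals as lattice sums.} Let $\kappa$ be so small that
$F(p_G)=\kappa B(p_G)<h_1$ for all $G$. Then $p_G$ lies inside
$\gamma=\gamma_{G,h_j}$ for $1\le j\le m$. For $t\in G$, the line $L_t=0$
meets the convex curve $\gamma$ in exactly two points, with abscissas
$x_t^-(\kappa)<x_t^+(\kappa)$. As $\kappa\to0$, the function
$F(x,\ell_t(x))$ tends to $A(x)$ uniformly on $|x-x_v|\le\delta$, and $A-h_j$
changes sign at $x^\pm_{v,j}$. Hence
\begin{equation}\label{abscissa}
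   \lim_{\kappa\to0}x_t^\pm(\kappa)=x^\pm_{v,j}\qquad\hbox{for every } t\in G .
\end{equation}

Keep $\kappa$ fixed for the moment. Since
$\eta\,dL_t/(L_t^2+\eta^2)=d\arctan(L_t/\eta)$, integration by parts and
dominated convergence give
$$
   \oint_\gamma g_t\,\frac{\eta\,dL_t}{L_t^2+\eta^2}
   =-\oint_\gamma\arctan\frac{L_t}{\eta}\;dg_t
   \ \longrightarrow\ -\frac\pi2\oint_\gamma\operatorname{sgn}(L_t)\,dg_t
   \qquad(\eta\to0).
$$
If $t\notin G$, then $L_t$ has constant sign on $\gamma$ and the limit is
zero. If $t\in G$, then $L_t>0$ on the arc that runs from the right
intersection point to the left one, and $L_t<0$ on the other arc. The limit
is then $\pi[g_t(x_t^+(\kappa))-g_t(x_t^-(\kappa))]$. Together with
\eqref{abscissa}, this shows that
$$
   \lim_{\kappa\to0}\ \lim_{\eta\to0}\ \oint_{\gamma_{G,h_j}}\omega
   =\pi\sum_{t\in G}\big[g_t(x^+_{v,j})-g_t(x^-_{v,j})\big].
$$
The right side is a sum with equal weights over a row. By \eqref{sep} and
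\eqref{omega},
$$
   \sum_{t\in G}g_t=c_G\,f_v,\qquad\hbox{where}\quad
   c_G:=\sum_{t\in G}u_v(t)\ne0 .
$$
By \eqref{interp}, the double limit is therefore $(-1)^j\pi c_G$. We fix
first $\kappa$ and then $\eta$ so small that $\oint_{\gamma_{G,h_j}}\omega$
has the sign of $(-1)^jc_G$ for all $G$ and $j$. By Lemma \ref{lem:PP}, for
small $\varepsilon$ the equation $dF+\varepsilon\omega=0$ has at least $m-1$
limit cycles in each of the $rk$ disjoint polygons $C_G$.

\smallskip
{\it Step 4: the degree.} The form
$$
   dF+\varepsilon\omega=A'(x)\,dx+\sum_{t\in\Xi}
   \left[\frac{2\kappa L_t}{\rho^2-L_t^2}
        +\frac{\varepsilon\eta\,g_t(x)}{L_t^2+\eta^2}\right]dL_t
$$
is rational, with common denominator
$$
   W:=\prod_{t\in\Xi}(\rho^2-L_t^2)(L_t^2+\eta^2)
$$
of degree $4m$. Since $\deg A'=2r-1\le2m-1$ and $\deg g_t\le2m-1$, we have
$W\,(dF+\varepsilon\omega)=P\,dy-Q\,dx$ with polynomials $P$ and $Q$ of degree
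less than $6m$. The factor $W$ has no zero in any $C_G$, so it does not
change the orbits there. All the limit cycles found in Step 3 are thus limit
cycles of \eqref{system}.
\end{proof}

Two points of $\Xi$ lie in at most one row, so that $rk\le\binom m2$. This is
the reason that Theorem \ref{thm:transfer} cannot go beyond the order $n^3$.

\subsection{The lower bound for the Hilbert number}
Fix $d$ and let $w\to\infty$. With the trigonometric system of Proposition
\ref{prop:exp}, Theorem \ref{thm:transfer} gives the exponent
$2+\frac{d-2}{3d+6}$, which tends to $7/3$. With Proposition \ref{prop:poly}
we have $m\asymp w^{2d+1}$ and $rk\asymp w^{3d}$, and the exponent is
$2+\frac{d-1}{2d+1}$. For instance, $d=2$ gives $\CH(n)\ge c\,n^{11/5}$.
Letting $d$ grow with $n$, we obtain our main result.

\begin{thm}\label{thm:main}
There is an absolute constant $C$ such that, for all large $n$, some planar
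polynomial vector field of degree at most $n$ has at least
$$
   n^{5/2}\exp\big(-C\sqrt{\log n\,\log\log n}\,\big)
$$
limit cycles.
\end{thm}

\begin{proof}
Let $m=m(d,w)$, $r$ and $k$ be as in Proposition \ref{prop:poly}. Since
$s+1\le dw$, we have
$$
   k\ge\frac{m}{2^d\,dw},\qquad m\le dw\,(2d)^d\,r^2 .
$$
As $m-1\ge m/2$, Theorem \ref{thm:transfer} yields
\begin{equation}\label{final}
   \CH(6m)\ge\frac{m^{5/2}}{2\,(dw)^{3/2}\,(8d)^{d/2}} .
\end{equation}
Let $d=\lceil\sqrt{\log n/\log\log n}\,\rceil$. Then
$m(d,2)=(d+1)(4d)^d=n^{o(1)}$, so for large $n$ there is a largest $w\ge2$
with $6m(d,w)\le n$. When $w$ is replaced by $w+1$, the number $s+1$ is at
most doubled, and $sw$ is multiplied by $(w+1)/(w-1)\le3$. Hence
$m\ge n/(12\cdot3^d)$. Also $w\le n^{1/d}$, since $w^d=r\le m$. As $\CH$ is
nondecreasing, \eqref{final} gives
$$
   \log\CH(n)\ge\frac52\log n-O\Big(d\log d+\frac{\log n}{d}\Big).
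$$
Both error terms are $O(\sqrt{\log n\,\log\log n}\,)$.
\end{proof}

\end{document}
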